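\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\CZ}{CZ}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{subsection}

\begin{document}

\title[Degenerations with finite symplectic monodromy]{Degenerations of
  minimal manifolds with finite symplectic monodromy}
\author{Claude}
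\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f: V\to U$ be a smooth polarized family of connected complex
projective manifolds with semiample canonical bundle, where $U$ is a
quasi-projective manifold of positive dimension. L\"u, Sun and Zuo
expect the hyperbolicity of moduli spaces to show in the topology of
$U$, see \cite{LSZ21} and \cite[Conj.~8.1.3]{Zuo22}.

\begin{conjecture}[Topological hyperbolicity]\label{conj:top}
  If the moduli map of $f$ is quasi-finite, then $\pi_1(U)$ has
  exponential growth.
\end{conjecture}

Their evidence comes from families that satisfy a Torelli theorem and
from elliptic surfaces. In general, the monodromy on cohomology may be
trivial, and it is already a problem to find one loop of infinite
order. For loops at infinity, this asks for a criterion of
N\'eron--Ogg--Shafarevich type: finite monodromy should imply good
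reduction. For curves, the mapping class group provides such a
criterion. For fibers with trivial canonical bundle, Hodge theory does,
provided that the limit is allowed canonical singularities
\cite{Wang03}. We prove a criterion for fibers of any dimension and any
Kodaira dimension. Two notions enter its statement.

\begin{defn}[Symplectic monodromy]
  Choose a closed two-form on $V$ that represents the polarization and
  is K\"ahler on the fibers. The orthogonal complements of the fibers
  form a symplectic connection, whose holonomy along contractible loops
  is Hamiltonian \cite[Chapt.~6]{MS98}. If $(M,\omega)$ is a fiber, the
  \emph{symplectic monodromy} is the resulting homomorphism
  $\pi_1(U)\to\Symp(M,\omega)/\Ham(M,\omega)$.
\end{defn}

Its kernel does not depend on the form. Indeed, Moser's argument allows
us to assume that two given forms agree on the fibers over a loop. Their
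difference is exact. If one holonomy is Hamiltonian, the other thus
differs from it by an isotopy of flux zero, and is Hamiltonian as well
\cite[Thm.~10.12]{MS98}.

\begin{defn}[Minimal degeneration]
  Let $B$ be a smooth curve and $0\in B$. A \emph{minimal degeneration}
  is a flat projective morphism $X\to B$ with connected fibers, smooth
  over $B\setminus\{0\}$, such that $(X,X_0)$ is log canonical and $K_X$
  is nef over $B$. It comes with a polarization over $B\setminus\{0\}$,
  which need not extend to $X$. We call $X_0$ the \emph{limit}.
\end{defn}

After a finite base change, any family as above over a punctured curve
extends to a minimal degeneration, by \cite{KKMS73} and
\cite[Thm.~1.1]{HX13}. Minimal degenerations are preserved by finite
base change, and their limits are semi log canonical
\cite[Chapt.~2]{Kollar23}. Our criterion reads as follows.

\begin{thm}\label{thm:main}
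  Let $X\to B$ be a minimal degeneration. If the symplectic monodromy
  around $0$ has finite order, then $X_0$ is irreducible and normal, and
  has canonical singularities.
\end{thm}

\begin{rem}
  In particular, a uniruled limit forces infinite order. For canonically
  polarized fibers, the order is infinite even in
  $\pi_0\Symp(M,\omega)$, see Theorem~\ref{thm:can} below.
\end{rem}

\begin{cor}\label{cor:pi1}
  Let $f: V\to U$ be as above, and let $B\setminus\{0\}\to U$ be a curve
  along which $f$ has a limit that is not normal, or not canonical. Then
  a small loop around $0$ has infinite order in $\pi_1(U)$. \qed
\end{cor}

\begin{rem}
  This falls short of Conjecture~\ref{conj:top}. We obtain no
  exponential growth, and no statement about $\pi_1(U)$ when all limits
  are canonical.
\end{rem}

\begin{rem}
  The closest earlier work is McLean's \cite{McLean16, McLean19}. For
  isolated singularities, he relates discrepancies to indices of
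  periodic orbits, and uses orbits of extremal index to produce Floer
  classes. See also \cite{FP24}, and \cite{BH26} for toric degenerations
  of Calabi--Yau manifolds. The cycles used below are Seidel's relative
  invariants \cite{Seidel08}, sorted by components of the central fiber
  in the spirit of \cite{GP21}.
\end{rem}

\section{Proof of Theorem~\ref*{thm:main}}

\subsection{Reduction to a semistable model}

After a base change, we may assume that the symplectic monodromy is
trivial. Embed the smooth part of the family by a power of the
polarization, take the closure, and blow up centers over $0$ until the
result is smooth, has a normal crossing central fiber and maps to $X$.
Semistable reduction \cite{KKMS73} now requires only a base change, a
normalization and a blow-up over $0$. Restricting to a disc, we obtain a
projective morphism $t: Y\to\Delta$ and a birational morphism
$\mu: Y\to X$, isomorphic away from the central fiber, with the
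following properties. The space $Y$ is smooth of dimension $n+1$, the
divisor $Y_0=\sum E_l$ is reduced with simple normal crossings, and a
power of the polarization extends to a relatively ample bundle $L$ on
$Y$. Write
\begin{equation}\label{eq:K}
  K_Y=N+\sum a_lE_l, \qquad\text{where } N:=\mu^*K_X.
\end{equation}
The $\Q$-divisor $N$ is relatively nef. Since $\mu^*X_0=Y_0$, the number
$a_l$ is the log discrepancy of $E_l$ with respect to $(X,X_0)$. Thus
$a_l\geq0$.

\begin{prop}\label{prop:gap}
  There is at most one index $l$ with $a_l<1$.
\end{prop}

Proposition~\ref{prop:gap} implies Theorem~\ref{thm:main}. The strict
transform of any component of $X_0$ has $a_l=0$. Hence $X_0$ is
irreducible, with strict transform $E_0$, say, and $a_l\geq1$ for
$l\neq0$. Adjunction gives
\begin{equation}\label{eq:adj}
  K_{E_0}=\mu^*(K_X+X_0)|_{E_0}+\sum_{l\neq0}(a_l-1)E_l|_{E_0}.
\end{equation}
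The different on the normalization of $X_0$ is minus the push-forward of
the last sum. On the other hand, it is effective and contains the
conductor \cite[Sect.~4.1]{Kollar13}. Both therefore vanish. As $X_0$ is
$S_2$, it is normal, and \eqref{eq:adj} shows that it is canonical.

To prove Proposition~\ref{prop:gap}, suppose to the contrary that
$a_1<1$ and $a_2<1$. The Floer cohomology of a Hamiltonian
diffeomorphism is generated by one element under the cap product. We
will see that $E_1$ and $E_2$ require two generators.

\subsection{Floer theory}\label{ssec:floer}

Let $(M,\omega)$ be a closed connected symplectic manifold, let
$\theta\in S^1=\R/2\pi\mathbb{Z}$, and equip $\Sigma=M\times S^1$ with a
form $\omega+d(H\,d\theta)$. Let $v$ be the vector field in the kernel
of this form with $d\theta(v)=1$. An \emph{orbit} is a closed flow line
of period $2\pi$. Assume that all orbits are nondegenerate, and choose
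compatible almost complex structures $J$ on the fibers of
$\Sigma\to S^1$. A \emph{trajectory} from $y$ to $x$ is a map
$u:\R\times S^1\to\Sigma$ over $S^1$ such that
\[
  \partial_su+J(\partial_\theta u-v)=0,\qquad
  u(-\infty,\cdot)=y,\qquad u(+\infty,\cdot)=x.
\]
Its energy is $\int|\partial_su|^2$. It is \emph{stationary} if
$\partial_su=0$.

Let $\Lambda$ be the ring of series $\sum c_kq^{\lambda_k}$ with
$c_k\in\Q$ and $0\leq\lambda_k\to\infty$, and let $CF$ be the free
$\Lambda$-module on the set of all orbits. Counting trajectories of
index one with weight $q^{\mathrm{energy}}$ defines the differential
$d$; those from $y$ to $x$ give the coefficient of $x$ in $dy$.
Likewise, trajectories of index $k$ define the cap product
$\alpha\cap\cdot$ with a class $\alpha\in H^k(M,\Q)$.

All counts are virtual counts on the compactifications by broken
solutions with sphere bubbles \cite{FO99, Pardon16}. We will evaluate
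them in two cases only. The count is $0$ if the compactified space is
empty, and $\pm1$ if it is a single regular solution. We need two
standard facts.

\begin{fact}\label{fact:pss}
  Let $\Gamma>2\pi(\max H-\min H)$. There is a cycle $e\in CF$ such that
  any cycle $c\in CF$ satisfies
  \[
    q^\Gamma c\;\in\;\Lambda e+\sum_{\deg\alpha>0}\Lambda\,(\alpha\cap e)
    +d\,CF.
  \]
\end{fact}

This is the Piunikhin--Salamon--Schwarz isomorphism together with its
energy estimate \cite{PSS96, FOOO19, Usher13}. The PSS map sends $1$ to
$e$ and $\alpha$ to $\alpha\cap e$, up to boundaries. Its composition
with the reverse map is homotopic over $\Lambda$ to $q^\Gamma$.

Next, let $t:\widehat Y\to\C$ be a proper holomorphic map from an almost
complex manifold $(\widehat Y,\widehat J)$. Let $\widehat\Omega$ be a
closed two-form which is nonnegative on complex lines, and positive on
those in $\ker dt$. Assume that near infinity, with $\log
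t=s+\ii\,\theta$ up to a constant, these data are pulled back from
$\Sigma$, so that holomorphic sections solve the trajectory equation.
The \emph{area} of a section is the integral of $\widehat\Omega$.

\begin{fact}\label{fact:sec}
  The count of holomorphic sections of index zero, weighted by
  $q^{\mathrm{area}}$ times the orbit to which they are asymptotic, is a
  cycle in $CF$. This remains true if we count only sections with
  prescribed intersection numbers with the components of $t^{-1}(0)$.
\end{fact}

This is the relative invariant of \cite{Seidel08, Lalonde04}. Those
sources restrict the fibers of $t$, so here we rely on the construction
of virtual counts and not on a statement printed in this form. The
critical points of $t$ do not affect the construction. A holomorphic
section is the same as an unparametrized holomorphic plane of degree one
over $\C$ in the smooth manifold $\widehat Y$. Such planes degenerate
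only by bubbling and by breaking in the end, and the charts and gluing
theorems for these two degenerations are those of \cite[Sects.~9, 10,
Apps.~B, C]{Pardon16}. The boundary in codimension one consists of a
section followed by a trajectory, and attaching a trajectory does not
change the intersection numbers.

\subsection{The monodromy at small radius}

The index $i$ will always be $1$ or $2$. Choose a K\"ahler form
$\Omega_0\in c_1(L)$ on $Y$, and a point of $E_i$ that lies on no other
component. Cutting off the terms of order at least three in a local
potential, we may assume that
$\Omega_0=\omega_{\mathrm{std}}+c\ii\,dt\wedge d\bar t$ in suitable
coordinates $(z,t)\in\C^n\times\C$ centered at this point.

Let $\sigma_l$ be the canonical section of $\mathcal{O}_Y(E_l)$, and put
$\ell_l=-\log|\sigma_l|^2$. We choose the Hermitian metrics so that
$\ell_l\geq1$, and so that near the chosen point of $E_i$ the functions
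$\ell_i+\log|t|^2$ and $\ell_l$, for $l\neq i$, are constant. We have
\[
  -\ii\,\partial\bar\partial\log\ell_l
  =\ell_l^{-2}\ii\,\partial\ell_l\wedge\bar\partial\ell_l
  -\ell_l^{-1}\ii\,\partial\bar\partial\ell_l,
\]
and $\partial\bar\partial\ell_l$ extends smoothly to $Y$. After
shrinking $\Delta$, we may thus fix $\eta>0$ with
$\eta\sum|\partial\bar\partial\ell_l|_{\Omega_0}\leq\frac12$, and obtain
\[
  \Omega:=\Omega_0-\eta\sum\ii\,\partial\bar\partial\log\ell_l
  \;\geq\;\tfrac12\Omega_0\qquad\text{on } Y\setminus Y_0.
\]
Norms of tangent vectors refer to $\Omega$. Shrinking further, we find
$\rho>0$ and disjoint \emph{tubes}
$Z_i=\{|z|\leq\rho\}\times\Delta\subset Y$, on which $\Omega$ is the sum
of $\omega_{\mathrm{std}}$ and a rotation-invariant form on the punctured
disc. Set $\hbar:=\pi\rho^2/2$.

Let $\Sigma_r=\{|t|=r\}$, and let $v$ be the horizontal lift of
$\partial_\theta$. The vertical tangent bundle of $Y\setminus Y_0$
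extends to the vector bundle $\sT=T_{Y/\Delta}(-\log Y_0)$ on $Y$, with
$c_1(\sT)=-K_Y$. A loop $\gamma$ which is short with respect to
$\Omega_0$ bounds a disc $D_\gamma$ in a small geodesic ball of $Y$,
whose $\Omega_0$-area is $O(\operatorname{length}(\gamma)^2)$. We use
$D_\gamma$ to trivialize $\sT$ along $\gamma$.

\begin{claim}\label{claim:flow}
  We have $|v|=O(1/|\log r|)$ on $\Sigma_r$. If $r$ is small, then any
  orbit $y\subset\Sigma_r$ satisfies the following.
  \begin{enumerate}
  \item $D_y\cdot E_l\geq0$ for all $l$.
  \item The mean index of $y$ has absolute value less than $1/2$.
  \end{enumerate}
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:flow}]
  We use quasi-coordinates, as in \cite{Kobayashi84}. By compactness, it
  suffices to check the assertions along a subsequence of any sequence
  of points $p_j\notin Y_0$ that converges to a point $p\in Y_0$. Take
  coordinates $(z_0,\dots,z_k,z')$ at $p$ with $t=z_0\cdots z_k$, and
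  number the components through $p$ accordingly for this proof. Put
  \[
    R_l=-\log|z_l(p_j)|^2,\qquad R=\sum_{l\leq k} R_l=-\log|t(p_j)|^2,
    \qquad \tau_l=R_l/R.
  \]
  All $R_l$ tend to infinity, and we may assume that the $\tau_l$
  converge. Substitute
  \[
    z_l=z_l(p_j)\,e^{R_l\zeta_l},\qquad |\zeta_l|<1/4.
  \]
  As functions of $\zeta$, the $z_l$ tend to zero with all derivatives,
  and $\ell_l/R_l$ tends to $1-2\operatorname{Re}\zeta_l$. Near $p$, the
  form $\Omega$ has a potential $\varphi-\eta\sum_{l\leq k}\log\ell_l$,
  with $\varphi$ smooth and strictly plurisubharmonic. In the
  coordinates $(\zeta,z')$, it therefore converges in $C^\infty$ to the
  product K\"ahler form with potential
  \[
    \varphi(0,z')-\eta\sum_{l\leq k}\log(1-2\operatorname{Re}\zeta_l).
  \]

  Up to a constant, $\log t=R\sum\tau_l\zeta_l$. So $Rv$ is the vector
  field that is orthogonal to the level sets of $\sum\tau_l\zeta_l$, and
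  along which this function has derivative $\ii$. It follows that $Rv$
  converges in $C^\infty$, and that at $p_j$
  \[
    d\zeta_l(Rv)=\ii\,\tau_l/|\tau|^2+o(1),
    \qquad\text{where } |\tau|^2=\sum\tau_l^2\geq1/(n+1).
  \]
  This proves the bound on $|v|$. It also shows that, for times up to
  $2\pi$, the flow of $v$ converges to the identity in $C^1$, in the
  coordinates $(\zeta,z')$.

  Now let $y$ be an orbit through $p_j$. The integer $D_y\cdot E_l$ is
  the winding number of $z_l$, which equals $\tau_l^2/|\tau|^2+o(1)$.
  This proves (1). The constant vector fields tangent to the level sets
  are constant linear combinations of the $z_l\partial_{z_l}$ and the
  $\partial_{z'}$. They give a frame of $\sT$ near $p$, and hence over
  $D_y$. If the frame is chosen unitary at $p_j$, then both its Gram
  matrix along $y$ and the linearized flow tend to the identity. This
  proves (2).
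\end{proof}

Radial parallel transport identifies $Y\setminus Y_0$ with the product
of $\Sigma_r$ and an interval, with coordinate $s=\log(|t|/r)$. Since
$\iota_{\partial_s}\Omega=|v|^2d\theta$, we have
\begin{equation}\label{eq:collar}
  \Omega=\Omega|_{\Sigma_r}+d(\kappa\,d\theta),\qquad\text{where }
  \kappa|_{s=0}=0 \text{ and } \partial_s\kappa=|v|^2.
\end{equation}
By Claim~\ref{claim:flow}, the function $\kappa$ is bounded
independently of $r$. Since the monodromy is Hamiltonian, one fixed
$\Sigma_{r_0}$ has the form considered in Section~\ref{ssec:floer}. By
\eqref{eq:collar}, the same holds for all $\Sigma_r$, with functions
$H_r$ that are uniformly bounded. Fix numbers
\[
  \Gamma>2\pi\sup_r\,(\max H_r-\min H_r)\qquad\text{and}\qquad
  \Theta:=2\Gamma+2\hbar.
\]

Given a small $r$, add to $H_r$ a function $g$ on $\Sigma_r$ that equals
$\frac\delta2|z|^2$ on the tubes, where $0<\delta<1/2$, and is generic
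elsewhere. We take $g$ so small in $C^\infty$ that
Claim~\ref{claim:flow} and the inequality for $\Gamma$ persist, and keep
the letter $v$ for the perturbed field. On $Z_i\cap\Sigma_r$, the flow is
now $z\mapsto e^{-\ii\,\delta\theta}z$. Its only orbit there is
$x_i:=\{z=0\}$, and all orbits in $\Sigma_r$ are nondegenerate.

For an orbit $y$, let $\deg y$ be the index of a Cauchy--Riemann operator
on the trivial bundle over the plane which, near infinity, is the
linearized trajectory equation at $y$, in the trivialization given by
$D_y$. Depending on sign conventions, $\deg y=n\pm\CZ(y)$. The
Conley--Zehnder index $\CZ(y)$ is an integer that differs from the mean
index by at most $n$ \cite{SZ92}. For $x_i$, the operator is conjugate to
$\bar\partial$ acting on $\C^n$-valued functions with decay
$|t|^{-\delta}$. This operator is invertible, because
$\mathcal{O}_{\mathbb{P}^1}(-1)$ has no cohomology. We conclude that
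\begin{equation}\label{eq:deg}
  \deg y\geq0 \text{ for all orbits } y,\qquad\text{and}\qquad
  \deg x_i=0.
\end{equation}

Finally, choose $J$ close to the complex structure of the fibers, equal
to it on the tubes, and generic elsewhere. Along a trajectory that stays
in a tube, $\log|z|$ is subharmonic and tends to $-\infty$ at both ends,
so the trajectory is stationary. All non-stationary trajectories thus
meet the set where $J$ is generic, and are regular \cite{FHS95}. In
particular, they have index at least one.

\subsection{Trajectories that end at $\boldsymbol{x_i}$}

Let $\chi_i: CF\to\Lambda$ denote the coefficient of $x_i$.

\begin{claim}\label{claim:traj}
  If $r$ is small, then any trajectory of energy at most $\Theta$ that
  ends at $x_i$ is stationary. Moreover,
  \[
    \chi_i(dc)\equiv\chi_i(\alpha\cap c)\equiv0\mod q^\Theta
  \]
  for all $c\in CF$ and all classes $\alpha$ of positive degree.
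\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:traj}]
  Let $u$ be such a trajectory, starting at $y$, and consider the class
  $A=D_y+u-D_{x_i}\in H_2(Y,\mathbb{Z})$. We show first that $N\cdot
  A\geq0$.

  Choose $m$ such that $mN$ is Cartier, and $\varepsilon>0$ with
  $3\varepsilon\Theta<1/(3m)$. Since $N$ is nef, it is represented by a
  smooth closed $(1,1)$-form $\nu$ on $Y$ with
  $\nu\geq-\varepsilon\Omega$. The constants $C$ below depend on $\nu$
  and $\varepsilon$, but not on $r$ or $u$. If $J$ is close enough to the
  complex structure, then $\nu(w,Jw)\geq-2\varepsilon|w|^2$ for vertical
  vectors $w$. As $\partial_\theta u=J\partial_su+v$, we obtain
  \begin{equation}\label{eq:nu}
    \nu(\partial_su,\partial_\theta u)\geq
    -3\varepsilon|\partial_su|^2-C|v|^2.
  \end{equation}

  Call $s\in\R$ \emph{good} if
  $\int_{S^1}|\partial_su(s,\cdot)|^2\leq\varepsilon_0$, for a small
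  number $\varepsilon_0$. If $s$ is good, the loop $u(s,\cdot)$ is short,
  and the integral of $\nu$ over its disc has absolute value at most
  $C(\varepsilon_0+\sup|v|^2)$. The remaining $s$ form a bounded set of
  measure at most $\Theta/\varepsilon_0$. Cutting $u$ along good circles
  and inserting their discs, we can therefore write $A$ as a finite sum
  of spheres $A_k$, each made of two such discs and a part of $u$ of
  length at most $\Theta/\varepsilon_0+1$. By \eqref{eq:nu},
  \[
    N\cdot A_k\geq-3\varepsilon\Theta-C\varepsilon_0
    -C(\Theta/\varepsilon_0+1)\sup|v|^2.
  \]
  If first $\varepsilon_0$ and then $r$ are chosen small, the right hand
  side exceeds $-1/m$. Since $mN\cdot A_k$ is an integer, we get $N\cdot
  A_k\geq0$, and hence $N\cdot A\geq0$.

  The cylinder $u$ avoids $Y_0$. The disc $D_{x_i}$ meets $E_i$ once and
  no other component. By \eqref{eq:K} and Claim~\ref{claim:flow},
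  \[
    c_1(\sT)\cdot A=-N\cdot A-\sum a_l\,(D_y\cdot E_l)+a_i\leq a_i<1.
  \]
  The left hand side is an integer, so it is at most zero. The index
  formula and \eqref{eq:deg} now give
  \[
    \ind u=\deg x_i-\deg y+2c_1(\sT)\cdot A\leq0.
  \]
  It follows that $u$ is stationary.

  For the second assertion, consider a broken trajectory with bubbles,
  of total energy at most $\Theta$, that ends at $x_i$. Starting from
  the last cylinder, we see that all its cylinders are stationary at
  $x_i$. Each bubble $S$ lies in a smooth fiber and satisfies $N\cdot
  S\geq-2\varepsilon\Theta>-1/m$, so that $c_1(\sT)\cdot S=-N\cdot
  S\leq0$. The total index is therefore at most zero. Since $d$ and
  $\alpha\cap\cdot$ count solutions of positive index, the relevant
  compactified moduli spaces are empty.
\end{proof}

\subsection{Sections that end at $\boldsymbol{x_i}$}

We attach a cylindrical end to $\{|t|\leq r\}$, and obtain
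\[
  \widehat Y=\{|t|\leq r\}\cup\bigl(\Sigma_r\times[0,\infty)\bigr)\to\C.
\]
The tubes extend to $\{|z|\leq\rho\}\times\C$.

On $\{|t|\leq r\}$, put
$\widehat\Omega=\Omega_0+\eta\sum\ii\,\partial\bar\partial\psi(\ell_l)$.
Here $\psi$ is a smooth convex function that is eventually constant, and
equals $-\log$ on an interval $[1,\ell]$ so long that
$\widehat\Omega=\Omega$ near $\Sigma_r$. As $|\psi'|\leq1$, this is a
smooth K\"ahler form. On the end, put
\[
  \widehat\Omega=\Omega|_{\Sigma_r}+d(\widehat\kappa\,d\theta),\qquad
  \widehat\kappa=\bigl(1-\beta(s)\bigr)\,\kappa\bigl(\cdot,\sigma(s)\bigr)
  +\beta(s)\,(c_0+g).
\]
Both $\sigma$ and $\beta$ are non-decreasing. The function $\sigma$
equals $s$ near $0$ and is a small constant for $s\geq1$, while $\beta$
is $0$ for $s\leq1$ and $1$ for $s\geq2$. The constant $c_0$ is small,
subject to $c_0+g\geq\kappa(\cdot,\sigma(1))$. Then
$\partial_s\widehat\kappa\geq0$, and the two definitions match by
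\eqref{eq:collar}.

Choose compatible almost complex structures on the fibers over the end
that interpolate between the complex structure and $J$, and are standard
on the tubes. Extend them to $\widehat J$ by lifting the complex
structure of $\C$ to the horizontal spaces. This is the setting of
Fact~\ref{fact:sec}. Let $c_i\in CF$ be the cycle that counts sections
whose intersection number is one with $E_i$ and zero with all other
components.

On the $i$-th tube, we can write
\[
  \widehat\Omega=d\lambda+t^*\xi_i,\qquad
  \lambda=\tfrac12\operatorname{Im}(\bar z\cdot dz)
  +\tfrac12\beta\delta|z|^2d\theta,
\]
where $\xi_i\geq0$ is a two-form on $\C$. Its total mass $\varepsilon_i$
is the area of the \emph{central section} $z=0$. By Stokes' theorem,
$\varepsilon_i=2\pi c_0+O(1/|\log r|)$. Taking $r$, $g$ and $c_0$ small,
we may assume that $\varepsilon_i<\hbar$.

\begin{claim}\label{claim:sec}
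  Modulo $q^\hbar$, we have $\chi_i(c_i)\equiv\pm q^{\varepsilon_i}$ and
  $\chi_1(c_2)\equiv\chi_2(c_1)\equiv0$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:sec}]
  Let $u$ be a holomorphic section asymptotic to $x_i$, other than the
  central one. We show that its area exceeds $\hbar$. Take a regular
  value $\rho'<\rho$ of $|z\circ u|$, close to $\rho$. Let $W\subset\C$
  be the unbounded component of the set where $u$ lies in the $i$-th
  tube and $|z|<\rho'$. On $W$, the equation for $u$ reads
  $\partial_sz+\ii\,\partial_\theta z=\beta\delta z$. Hence
  \[
    z=e^{\delta b(s)}w(t),\qquad\text{where } b(s)=\int_0^s\beta
  \]
  and $w$ is holomorphic. If $w$ were zero, $W$ would have no boundary
  and $u$ would be central. So $w$ has a zero of finite order $k\geq1$ at
  infinity. Since $b$ is convex, $\log|z|$ is subharmonic, and near
  infinity it behaves like $-(k-\delta)s$. Consequently,
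  \[
    \int_{\partial W}*\,d\log|z|\geq2\pi(k-\delta).
  \]
  A direct computation gives $u^*\lambda=\frac12|z|^2*d\log|z|$. As
  $u^*\widehat\Omega\geq0$ everywhere, the area of $u$ is at least
  \[
    \int_Wu^*d\lambda=\tfrac12\rho'^2\int_{\partial W}*\,d\log|z|
    \geq\pi\rho'^2(1-\delta)>\hbar.
  \]

  Now consider a broken section with bubbles that ends at $x_i$ and has
  area less than $\hbar$. Its cylinders are stationary by
  Claim~\ref{claim:traj}, so its plane is the central section. A
  nonconstant holomorphic sphere in a fiber that passes through the
  center of a tube has area at least $\pi\rho^2$, by Lelong's
  inequality. There are thus no bubbles and, by stability, no cylinders.
  The central section is the only configuration left. It meets only
  $E_i$, and its linearized operator is the invertible operator found
  before \eqref{eq:deg}.
\end{proof}

\subsection{End of the proof}

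Apply Fact~\ref{fact:pss} to $c_1$ and $c_2$. By
Claim~\ref{claim:traj}, there are $\lambda_1,\lambda_2\in\Lambda$ such
that
\[
  q^\Gamma\chi_i(c_j)\equiv\lambda_j\,\chi_i(e)\mod q^\Theta
  \qquad\text{for } i,j\in\{1,2\}.
\]
The matrix on the right has determinant zero. Hence
$q^{2\Gamma}\det(\chi_i(c_j))$ is divisible by
$q^\Theta=q^{2\Gamma+2\hbar}$. By Claim~\ref{claim:sec}, however, the
lowest term of $\det(\chi_i(c_j))$ is $\pm
q^{\varepsilon_1+\varepsilon_2}$, and
$\varepsilon_1+\varepsilon_2<2\hbar$. This contradiction proves
Proposition~\ref{prop:gap}, and with it Theorem~\ref{thm:main}.

\section{Families of canonically polarized manifolds}

If the polarization is the canonical bundle, Hamiltonian isotopies may
be replaced by symplectic ones.

\begin{thm}\label{thm:can}
  Consider a smooth family of canonically polarized manifolds over
  $B\setminus\{0\}$. If its stable limit is not normal, or not canonical,
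  then the holonomy around $0$ has infinite order in the symplectic
  mapping class group $\pi_0\Symp(M,\omega)$.
\end{thm}
\begin{proof}
  Otherwise, after a base change, the family extends to a stable family,
  and its restriction to a small circle is a trivial symplectic bundle
  $M\times S^1$. The first Chern class of the vertical tangent bundle is
  then pulled back from $M$, and so is the class of the polarization.
  Parallel transport is thus an isotopy of flux zero, and the holonomy
  is Hamiltonian. A stable family is a minimal degeneration, so this
  contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}
  Theorem~\ref{thm:can} applies to degenerations that rational cohomology
  does not detect. Examples are stable degenerations of surfaces that
  acquire only Wahl singularities, whose Milnor fibers are rational
  homology balls, and their products with a fixed canonically polarized
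  manifold.
\end{rem}

\end{document}
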